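\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\PP{{\mathbb P}}
\def\A{{\mathcal A}}
\def\D{{\mathcal D}}
\def\E{{\mathcal E}}
\def\F{{\mathcal F}}
\def\K{{\mathcal K}}
\def\O{{\mathcal O}}
\def\P{{\mathcal P}}
\def\T{{\mathcal T}}
\def\W{{\mathcal W}}
\def\Y{{\mathcal Y}}
\def\M{{\mathbf M}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
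\newcommand{\Fuk}{\mathrm{Fuk}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\hmu}{\hat{\mu}}

\begin{document}
\title[Hochschild cohomology and the Conley conjecture]{Hochschild cohomology and the Conley conjecture for K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study periodic points of symplectomorphisms of K3 surfaces by means of their mirror autoequivalences.
We prove the Conley conjecture for the whole symplectic Torelli group: for any K\"ahler form, every symplectomorphism acting trivially on cohomology has infinitely many periodic points.
No non-degeneracy is assumed.
On the way, we identify fixed-point Floer cohomology with Hochschild cohomology whenever the Fukaya category is non-zero and smooth, in particular for all integral K\"ahler forms.
This gives the equality of the Floer-theoretic entropy and the Hochschild entropy asked for by Kikuta--Ouchi.
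\end{abstract}
\maketitle

\section{Introduction}
\subsection{Floer-theoretic entropy and Hochschild entropy}
Let $(X,\omega)$ be a {\it symplectic K3 surface}, that is, a complex K3 surface equipped with a K\"ahler form.
A symplectomorphism $\phi$ has its fixed-point Floer cohomology $HF^*(\phi)$, and the induced autoequivalence $\phi_*$ of the derived Fukaya category has its Hochschild cohomology $HH^*(\phi_*):=\Ext^*(\phi_*,\id)$.
Their growth rates
\begin{align*}
h_{\mathrm{Floer}}(\phi)&:=\limsup_{n\to\infty}\frac1n\log\dim HF^*(\phi^n),\\
h_{HH^*}(\phi_*)&:=\limsup_{n\to\infty}\frac1n\log\dim HH^*(\phi_*^n)
\end{align*}
are the {\it Floer-theoretic entropy} and the {\it Hochschild entropy}.
Kikuta--Ouchi introduced the latter for smooth proper categories and bounded it above by the categorical entropy $h_{\mathrm{cat}}$.
They asked whether the two growth rates agree, and suggested comparing the underlying vector spaces through the graph of $\phi$ \cite[Question 6.2]{KO}.

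Comparisons of this kind are known in other settings, see \cite{Gan1,JYZ} for the cohomology groups and \cite{KK,Lee} for entropies of exact symplectomorphisms.

\subsection{Periodic points in the symplectic Torelli group}
We call $\phi$ a {\it Torelli symplectomorphism} if it acts trivially on $H^*(X,\ZZ)$.
Such a map is in general far from being Hamiltonian.
The group of their isotopy classes, the symplectic Torelli group, can be infinitely generated \cite{SS}, and it can contain elements of positive categorical entropy \cite[Theorem 5.2]{KO}.
For certain words in Dehn twists, Gong--Wang--Xue obtain Floer-theoretic growth and positive topological entropy \cite{GWX}.
These results concern particular mapping classes.

For the trivial mapping class there is a statement valid for every map, namely the Conley conjecture.
After the work of Salamon--Zehnder \cite{SZ}, Hingston \cite{Hin} and Ginzburg \cite{Gin}, its Calabi--Yau case was settled as follows.

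\begin{thm}[Ginzburg--G\"urel \cite{GG1}, Hein \cite{Hei}]\label{Ham}
A Hamiltonian diffeomorphism of a closed symplectic manifold with $c_1=0$ has infinitely many periodic points.
\end{thm}

Translations of a torus show that triviality on cohomology cannot replace the Hamiltonian assumption in general.
The later developments, such as \cite{ABF,BSWX}, treat maps which are symplectically isotopic to the identity, where the isotopy is used to compute Floer homology.
We are thus led to the following.

\begin{prob}\label{prob}
\begin{enumerate}
\item Does the action of $\phi$ on the Fukaya category determine $HF^*(\phi)$?
\item Does every Torelli symplectomorphism of a K3 surface have infinitely many periodic points?
\end{enumerate}
\end{prob}

The Lefschetz theorem does not help with (2), since all iterates have Lefschetz number $24$.

\subsection{Main results}
Our main theorem solves Problem \ref{prob} (2).

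\begin{thm}[Theorem \ref{Conley}]\label{intro-Conley}
Every Torelli symplectomorphism $\phi$ of a symplectic K3 surface has infinitely many periodic points.
If $\phi$ has finitely many fixed points, then every sufficiently large prime is the minimal period of a periodic point.
\end{thm}

There is no condition on the K\"ahler class, on the mapping class or on the fixed points.
For arbitrary symplectomorphisms we deduce the following.

\begin{cor}[Corollary \ref{unipotent}]
If a symplectomorphism of a symplectic K3 surface has finitely many periodic points, then some power of it acts on $H^2(X,\ZZ)$ by a non-trivial unipotent isometry.
In particular, if $[\omega]^\perp\cap H^2(X,\ZZ)$ has no non-zero isotropic vector, then every symplectomorphism has infinitely many periodic points.
\end{cor}

The first ingredient is an answer to Problem \ref{prob} (1), obtained along the lines suggested in \cite[Section 6]{KO}.

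\begin{thm}[Theorem \ref{HF-HH}, Corollary \ref{entropy}]\label{intro-HF}
Suppose that the Fukaya category of $(X,\omega)$ is non-zero and smooth; this holds if $[\omega]$ is rational.
Then $HF^*(\phi)\simeq HH^*(\phi_*)$ for every graded symplectomorphism $\phi$, and
\[
h_{\mathrm{Floer}}(\phi)=h_{HH^*}(\phi_*)\le h_{\mathrm{cat}}(\phi_*).
\]
\end{thm}

Theorem \ref{intro-Conley} is then proved as follows.
After making $[\omega]$ rational, the homological mirror symmetry of Hacking--Keating \cite{HK} turns $\phi$ into a cohomologically trivial autoequivalence of an algebraic K3 surface.
Although $\phi$ need not be isotopic to the identity, this autoequivalence can be deformed to a shift by deforming the mirror surface.
Semicontinuity then shows that $HF^*(\phi)$ is non-zero in two degrees at distance four.
If a large prime is not a minimal period, this forces a symplectically degenerate maximum.
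We finally show that such a fixed point creates new periodic points in any mapping class.

We do not settle the unipotent case, nor the equality $h_{HH^*}=h_{\mathrm{cat}}$; see Section 5.

\bigskip
\noindent
{\bf Notation and Convention.}
We write $\Lambda$ for the universal Novikov field over $\CC$, and $(b_0,\dots,b_4)=(1,0,22,0,1)$.
Functors between derived categories are derived, and $\langle-\rangle$ denotes the thick closure.
For a K3 surface $Y$ and a kernel $\E\in\D^b(Y\times Y)$ with Fourier--Mukai functor $\Phi_\E$, we put
\[
HH^i(\Phi_\E):=\Ext^i(\E,\O_\Delta).
\]
For $Y$ over $\CC$, the group of autoequivalences acting trivially on $H^*(Y,\ZZ)$ is $\Aut^0(\D^b(Y))$.
The time-one map of a Hamiltonian $H$ is $\phi_H$.

\section{Algebraic K3 surface}
In this section $Y$ is a complex projective K3 surface.
We bound the Hochschild cohomology of $\Phi\in\Aut^0(\D^b(Y))$ from below by two successive deformations.
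The idea that an autoequivalence simplifies on a generic deformation of $Y$ is due to Huybrechts--Macr\`i--Stellari \cite{HMS}.

\subsection{Deformation to Picard rank one}
A perfect complex $E$ on a smooth proper variety $Z$ is {\it semiregular} if the semiregularity map $\sigma:\Ext^2(E,E)\to HH_{-2}(Z)$ is injective.
We use the theorem of Buchweitz--Flenner and Pridham in the following form.

\begin{thm}[{\cite{BF,Pri}, \cite[Theorem 4.1]{Per}}]\label{semireg}
Let $\mathcal Z\to B$ be a smooth proper family of complex varieties, and $E$ a semiregular perfect complex on a fiber $\mathcal Z_0$ with $\Ext^{<0}(E,E)=0$.
Suppose that the class of $E$ in topological K-theory extends to a flat section which is of Hodge type on every fiber.
Then $E$ extends to a perfect complex over an \'etale neighborhood of $0\in B$.
\end{thm}

\begin{lem}\label{rank-one}
For $\Phi\in\Aut^0(\D^b(Y))$, there exist a projective K3 surface $Y'$ of Picard rank one and $\Phi'\in\Aut^0(\D^b(Y'))$ such that $\dim HH^i(\Phi)\ge\dim HH^i(\Phi')$ for all $i$.
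\end{lem}
\begin{proof}
We first check that $\O_\Delta$ is semiregular.
A class $a\in\Ext^2(\O_\Delta,\O_\Delta)=HH^2(Y)$ is the value on $\O_\Delta$ of $a\otimes1\in HH^2(Y\times Y)$, so that
\[
\sigma(a)=(a\otimes1)\cap\ch(\O_\Delta).
\]
As a correspondence, $\ch(\O_\Delta)$ is the identity of $HH_*(Y)$, hence $\sigma(a)$ is the operator $a\cap-$.
It is non-zero for $a\ne0$, since $HH_*(Y)$ is a free $HH^*(Y)$-module of rank one.

The kernel $\E$ of $\Phi$ is the image of $\O_\Delta$ under the autoequivalence $\id\boxtimes\Phi$.
Thus $\E$ is semiregular and has no negative self-extensions.
Since $\Phi$ acts trivially on cohomology, $\E$ and $\O_\Delta$ have the same Chern character.
They therefore have the same class in the topological K-theory of $Y\times Y$, which is torsion-free.

Choose a polarization of $Y$ and a family $\Y\to B$ with $\Y_0=Y$ which is \'etale over the moduli stack of polarized K3 surfaces.
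The relative diagonal provides the flat section required in Theorem \ref{semireg}.
So, after an \'etale base change, $\E$ extends to a perfect complex on $\Y\times_B\Y$.

For $b$ in a Zariski neighborhood of $0$, its restriction $\E_b$ defines an autoequivalence, because the cones of the unit and the counit have closed supports disjoint from the central fiber.
The Chern character of $\E_b$ is that of the diagonal.
By semicontinuity we may also assume that $\dim\Ext^i(\E_b,\O_\Delta)\le\dim\Ext^i(\E,\O_\Delta)$ for all $i$.
Now take $Y'=\Y_b$ with $b$ very general.
\end{proof}

In Picard rank one the group is known.
Let $T_S$ denote the twist along a spherical object $S$.

\begin{thm}[{Bayer--Bridgeland \cite[Theorem 1.4]{BB}}]\label{BB}
If $Y$ has Picard rank one, then $\Aut^0(\D^b(Y))$ is generated by $[2]$ and the $T_S^2$, where $S$ runs over the spherical vector bundles.
\end{thm}

\subsection{Non-algebraic deformation}
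The next lemma is a version for kernels of an observation of Huybrechts--Thomas \cite{HT}.

\begin{lem}\label{twist}
Let $\Y\to D$ be a deformation of $Y$ over a disc, and $S$ a spherical vector bundle on $Y$ which does not extend to first order.
For each sign, there is a perfect complex on $\Y\times_D\Y$ which restricts to the kernel of $T_S^{\pm2}$ on the central fiber, and to $\O_\Delta$ on all other fibers.
\end{lem}
\begin{proof}
Let $\iota:Y\times Y\to\Y\times_D\Y$ be the inclusion of the central fiber, $\Delta_\Y$ the relative diagonal, and $P:=S^\vee\boxtimes S$.
Since $\iota^!=\iota^*[-1]$, the trace $P\to\O_\Delta$ corresponds by adjunction to a morphism $\iota_*P[-1]\to\O_{\Delta_\Y}$.
Let $\K$ be its cone.
Away from the central fiber, $\K$ is $\O_{\Delta_\Y}$.

By \cite[Section 3]{HT} we have
\[
\iota^*\iota_*P[-1]\simeq\Cone(o:P[-2]\to P),
\]
where $o$ is the obstruction to extending $P$ to first order.
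If $h\ne0$ in $\Ext^2(S,S)$ is the obstruction for $S$, then $o=\pm(h^\vee\boxtimes1-1\boxtimes h)$.
By adjunction, the induced morphism $\Cone(o)\to\O_\Delta$ extends the trace.
Therefore $\iota^*\K$ is, by definition, the kernel of the $\PP$-twist along the $\PP^1$-object $S$.
This twist is $T_S^2$ by \cite[Section 2]{HT}.

For $T_S^{-2}$, use the transpose of $\K^\vee[2]$, which restricts on each fiber to the kernel of the inverse functor.
\end{proof}

\begin{prop}\label{lower}
For $\Phi\in\Aut^0(\D^b(Y))$ there is an integer $m$ such that $\dim HH^{i+m}(\Phi)\ge b_i$ for $0\le i\le4$.
\end{prop}
\begin{proof}
By Lemma \ref{rank-one} and Theorem \ref{BB}, we may assume that $\mathrm{Pic}(Y)$ is generated by $\O_Y(1)$ and that, after a shift,
\[
\Phi=T_{S_1}^{\pm2}\circ\dots\circ T_{S_l}^{\pm2}
\]
with spherical vector bundles $S_j$.
Conjugation by $-\otimes\O_Y(N)$ preserves $HH^*(\Phi)$ and replaces $S_j$ by $S_j(N)$.
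So we may also assume $c_1(S_j)\ne0$ for all $j$.

Take a disc $D$ in the Kuranishi space of $Y$ transverse to the hypersurface where $\O_Y(1)$ deforms.
No $S_j$ extends to first order along $D$, since its determinant does not.
The convolution over $D$ of the complexes in Lemma \ref{twist} is a perfect complex $\E$ on $\Y\times_D\Y$.
Its central fiber is the kernel of $\Phi$, and its other fibers are $\O_\Delta$.

By Grauert's theorem, the direct image of $\E^\vee\otimes\O_{\Delta_\Y}$ is a perfect complex on $D$.
Its derived fiber at $0$ computes $HH^*(\Phi)$ by GAGA.
At $t\ne0$ it computes $\Ext^*(\O_\Delta,\O_\Delta)$ on $\Y_t\times\Y_t$.
The local-to-global spectral sequence of the latter has terms $H^p(\Y_t,\wedge^qT_{\Y_t})$ and degenerates by parity, so the dimensions are the $b_i$.
The claim follows from semicontinuity.
\end{proof}

\section{Symplectic K3 surface}
Let $(X,\omega)$ be a symplectic K3 surface.
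Every symplectomorphism admits a grading, which we fix.
Simple holomorphic spheres have virtual dimension $-2$.
Hence a generic compatible almost complex structure, and also a generic path of them, admits no non-constant holomorphic sphere.

\subsection{Local Floer homology}
In this section we use Floer homology $HF_*$ in characteristic zero.
It is graded by the Conley--Zehnder index, normalized as in \cite{GG2} so that a non-degenerate maximum of a small autonomous Hamiltonian has index $2$.
Passing to cohomology only shifts or reverses the grading.

A fixed point $x$ of $\phi$ has a mean index $\hmu(\phi,x)\in\RR$, which depends continuously on $(\phi,x)$ and satisfies $\hmu(\phi^k,x)=k\hmu(\phi,x)$.
If $x$ is isolated, it has a local Floer homology $HF^{\loc}_*(\phi,x)$ depending only on the graded germ of $\phi$.

\begin{dfn}
An isolated fixed point $x$ is a {\it symplectically degenerate maximum} (SDM) if $HF^{\loc}_j(\phi,x)\ne0$ for $j=\hmu(\phi,x)+2$.
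\end{dfn}

We recall four facts from \cite{SZ,Hin,Gin,GG2}.
All but the second are local, and so apply to any symplectomorphism.
\begin{itemize}
\item[(L1)] $HF^{\loc}_j(\phi,x)=0$ if $|j-\hmu(\phi,x)|>2$.
In particular, the index of a non-degenerate fixed point is within $2$ of its mean index.
\item[(L2)] Let $[\omega]$ be rational and $\Fix(\phi)$ finite.
If $HF_j(\phi)\ne0$, then $HF^{\loc}_j(\phi,x)\ne0$ for some $x$.
This follows from the action filtration.
\item[(L3)] Suppose that no eigenvalue of $d\phi_x$ other than $1$ is a $k$-th root of unity.
Then $x$ is an SDM of $\phi^k$ if and only if it is an SDM of $\phi$ (\cite[Section 5]{GG2}).
\item[(L4)] Near an SDM $x$, the map $\phi$ is generated by a Hamiltonian $K$ with the following properties.
We have $K_t(x)=0$, and $K_t<0$ on a fixed punctured neighborhood of $x$.
For every $\epsilon>0$ there is a symplectic basis of $T_xX$ in which $\|d^2K_t(x)\|<\epsilon$ for all $t$ (\cite[Section 4]{Gin}, \cite[Section 5]{GG2}).
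\end{itemize}

\subsection{Symplectically degenerate maxima}
For Hamiltonian diffeomorphisms, the following statement is the main step in the proof of Theorem \ref{Ham}.

\begin{prop}\label{SDM}
Let $x$ be an SDM of a symplectomorphism $\phi$.
For every sufficiently large $k$, there is $y\in\Fix(\phi^k)$ with
\[
1\le\hmu(\phi^k,y)-k\hmu(\phi,x)\le5.
\]
\end{prop}

As in \cite{GG1,Hei}, we localize the Floer complex in a short action window.
In place of their computation with bump functions we use Usher's boundary depth, together with an argument on constant trajectories in the manner of Kerman--Lalonde \cite{KL}.

\begin{lem}\label{regular}
Let $S(s,t)$ be symmetric $4\times4$ matrices, all positive semi-definite or all negative semi-definite, with $\sup\|S\|<2\pi$.
If $\xi\in W^{1,2}(\RR\times S^1,\CC^2)$ solves $\partial_s\xi+i\partial_t\xi+S\xi=0$, then $\xi=0$.
The same holds for the equation $i\partial_t\xi+S(t)\xi=0$ on $S^1$, if $S(t)$ is definite for some $t$.
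\end{lem}
\begin{proof}
Write $\xi=\xi_0+\xi_1$, where $\xi_0$ is the mean over $S^1=\RR/\ZZ$.
In the $L^2$ norm,
\[
\|S\xi\|^2=\|\partial_s\xi\|^2+\|\partial_t\xi\|^2\ge4\pi^2\|\xi_1\|^2 .
\]
Pairing the equation with $\xi_0$ gives $\langle S\xi,\xi_0\rangle=0$.
With $c:=\sup\|S\|$, semi-definiteness yields
\[
\|S\xi\|^2\le c\,|\langle S\xi,\xi\rangle|=c\,|\langle S\xi,\xi_1\rangle|\le\frac{c}{2\pi}\|S\xi\|^2 .
\]
Thus $S\xi=0$ and $\xi$ is constant, so $\xi=0$.
The argument on $S^1$ is the same.
\end{proof}

We fix notation for filtered complexes.
Let $\theta$ be a symplectomorphism which is the identity, with the trivial grading, on a ball around $x$.
Let $H$ be a Hamiltonian vanishing for $t$ near $0$ and $1$, with $\theta\circ\phi_H$ non-degenerate.
The Floer complex $CF_*(\theta,H)$ of $\theta\circ\phi_H$ is generated by the trajectories $\gamma$ of $H$ with $\theta(\gamma(1))=\gamma(0)$, each equipped with a capping $u$.
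Here a capping is a class of paths in the twisted loop space from the constant $x$ to $\gamma$.
The action of a generator is
\[
-\int u^*\omega+\int_0^1H_t(\gamma(t))\,dt .
\]
For an interval $I$, let $CF^I_*(\theta,H)$ be the subquotient complex of generators with action in $I$.
A decreasing homotopy of Hamiltonians induces a chain map on $CF_*^I$, and the energy of a trajectory counted by this map is at most the drop in action.

\begin{proof}[Proof of Proposition \ref{SDM}]
{\it Step 1: three Hamiltonians.}
Extend the Hamiltonian in (L4) to $X$ so that $K_t<0$ on $X\setminus\{x\}$.
Then $\theta:=\phi\circ\phi_K^{-1}$ is the identity on a Darboux ball $B=B(5r)$ centered at $x$.
We grade $\phi$ so that $\theta$ is trivially graded on $B$; then $\hmu(\phi,x)=0$ by (L4).

Put $\epsilon:=(r/100)^2$.
Choose a ball $U\Subset B(r)$ around $x$ whose displacement energy satisfies $4e(U)<\epsilon$, and a smaller ball $U_0\Subset U$ around $x$.
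Choose $\eta>0$ with $K_t\le-\eta$ outside $U_0$, and a function $g:X\to[0,\eta]$ supported in $U$ with $g=\eta$ on $U_0$.
From now on we fix any $k$ with $k\eta>2\epsilon$, and set
\[
I:=[k\eta,k\eta+\epsilon).
\]

We have
\[
\phi^k=\theta^k\circ(\theta^{-(k-1)}\phi_K\theta^{k-1})\circ\dots\circ(\theta^{-1}\phi_K\theta)\circ\phi_K .
\]
After concatenation and reparametrization, $\theta^{-k}\phi^k$ is therefore generated by a Hamiltonian $a(t)\widetilde K_t$.
Here $a\ge0$ vanishes near $\frac1k\ZZ$, $\int_0^1a\,dt=k$, and each $\widetilde K_t$ is of the form $K_s\circ\theta^j$.
Since $\theta$ preserves $U_0$, we have $\widetilde K_t+\eta\le g$.

Let $\rho$ be a Morse function which equals $|z|^2$ on $B$ and has $x$ as its only local minimum.
For small $\delta>0$, define
\[
F:=a\,(\eta-\delta\rho),\qquad G:=a\,(g-2\delta\rho),\qquad H:=a\,(\widetilde K+\eta-3\delta\rho).
\]
Then $F\ge G\ge H$, with strict inequalities on $\Omega:=\{a>0\}\times(X\setminus\{x\})$.
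For all three, $x$ is a constant orbit of action $k\eta$.

We will use the complexes of $(\id,F)$, $(\id,G)$, $(\theta^k,G)$ and $(\theta^k,H)$.
Choose paths of almost complex structures without spheres, one for $\id$ and one for $\theta^k$, which agree on $B$ and are standard on the shell $V:=B\setminus\overline{B(r)}$.
At $x$, let them be standard in a symplectic basis for which $\|a(t)\,d^2\widetilde K_t(x)\|<1$ for all $t$.
This is possible by (L4).

For small $\delta$, Lemma \ref{regular} applies to the Hessians at $x$ along the linear homotopies from $F$ to $G$ and from $G$ to $H$.
Hence $x$ stays non-degenerate, of index $2$, and the constant continuation trajectory at $x$ is regular.
We achieve non-degeneracy and transversality elsewhere by perturbations of size $o(\delta)$ supported in $\Omega$ (see \cite{FHS}), keeping the homotopies decreasing.

A continuation trajectory from $x$ to a generator of action at least $k\eta$ has zero energy, so it is constant.
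Both continuation maps therefore satisfy
\begin{equation}\label{leading}
x\longmapsto\pm x+(\text{terms of action}<k\eta).
\end{equation}

\smallskip
{\it Step 2: $x$ is a boundary in $CF^I_*(\id,G)$.}
For small $\delta$, the generator $x$ of $CF_*(\id,F)$ represents the fundamental class, being the only maximum of a small Morse function.
Let $z\in CF_2(\id,G)$ be its image.

For a Hamiltonian supported in $U$, the spectral invariant of the fundamental class and the boundary depth are both at most $4e(U)$, by \cite{Ush1} and \cite[Corollary 5.12]{Ush2}.
Both quantities are $C^0$-continuous in the Hamiltonian, and $G\to ag$ as $\delta\to0$.
So both are less than $\epsilon$ for $G$.

The first bound gives a cycle $z'$ of action less than $\epsilon$ which is homologous to $z$.
The second gives a chain $w$ of action less than $k\eta+\epsilon$ with $\partial w=z-z'$.
By (\ref{leading}), $\partial w=\pm x$ in $CF_*^I(\id,G)$.

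\smallskip
{\it Step 3: $x$ is a boundary in $CF^I_*(\theta^k,G)$.}
Let $\theta'$ be $\id$ or $\theta^k$.
On $V$ the flow of $G$ is close to a slow rotation, so no generator meets the sphere $\partial B(3r)$.
Call a generator {\it interior} if it lies in $B(3r)$ and is capped in $B$.
We claim that, for small $\delta$, a trajectory counted in $CF_*^I(\theta',G)$ with one interior end is contained in $B(3r)$.

Suppose that $u$ is a counterexample.
Translate it so that, coming from the interior end, $u(s,\cdot)$ first meets $\partial B(3r)$ at $s=0$.
Then the loop $u(0,\cdot)$, capped in $B$, has action in $I$, and $u$ has energy less than $\epsilon$.

If this happens for a sequence $\delta\to0$, a subsequence converges in $C^\infty_{\loc}$, as there are no spheres.
The limit $v$ has energy at most $\epsilon$ and is holomorphic on $v^{-1}(V)$.
The loop $v(0,\cdot)$ passes through a point $p\in\partial B(3r)$, and its action for $ag$ is at least $k\eta$.

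Choose $s_-\in[-2,-1]$ and $s_+\in[1,2]$ with $\int_0^1|\partial_sv(s_\pm,t)|^2dt\le\epsilon$.
The part of the curve $v(s_\pm,\cdot)$ lying in $V$ has length at most $\sqrt\epsilon=r/100$.
So each of these two curves either misses $\{3r/2\le|z|\le9r/2\}$, or is a loop in $V$ of length at most $r/100$.

Let $C$ be the image of $[s_-,s_+]\times[0,1]$.
If $C$ is not contained in the ball of radius $r$ around $p$, then the distance from $p$ takes every value in $[0,r]$ on $C$.
We can then find $q\in C$ with $|q-p|\le r$ at distance more than $r/10$ from both curves.
The monotonicity inequality at $q$ gives energy at least $\pi(r/10)^2>\epsilon$, which is impossible.

Thus $C\subset V$, where $g=0$.
By the isoperimetric inequality the short loop $v(s_-,\cdot)$ has action at most $\epsilon$.
Hence $v(0,\cdot)$ has action at most $2\epsilon<k\eta$.
This contradiction proves the claim.

By the claim, the interior generators span a direct summand of the complex $CF^I_*(\theta',G)$.
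This summand depends only on the data on $B$, so it is the same for $\theta'=\id$ and $\theta'=\theta^k$.
Projecting $w$ to it, we see that $x$ is a boundary in $CF^I_*(\theta^k,G)$.

\smallskip
{\it Step 4: conclusion.}
By (\ref{leading}), $x$ is also a boundary in $CF^I_*(\theta^k,H)$.
So $\theta^k\circ\phi_H$ has a fixed point of index $3$, whose mean index lies in $[1,5]$ by (L1).
As $\delta\to0$, the map $\theta^k\circ\phi_H$ converges to $\phi^k$ in $C^\infty$.
Any limit $y$ of these fixed points has the required property.
\end{proof}

\subsection{Rational K\"ahler classes}
The following lemma will allow us to apply mirror symmetry to an arbitrary K\"ahler form.

\begin{lem}\label{rational}
Let $\phi$ be a Torelli symplectomorphism of $(X,\omega)$ with finitely many fixed points.
There exist a symplectic form $\omega'$, isotopic to a K\"ahler form with rational class, and a Torelli symplectomorphism $\phi'$ of $(X,\omega')$, such that $\phi$ and $\phi'$ have the same fixed points and the same graded local Floer homology.
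\end{lem}
\begin{proof}
Choose rational classes $\alpha_\nu\to[\omega]$, and project the period plane of $X$ to $\alpha_\nu^\perp$.
By the local Torelli theorem, the resulting planes are the periods of complex structures converging to the given one.
By Kodaira--Spencer stability, these carry K\"ahler forms converging to $\omega$.
Adding small harmonic $(1,1)$-forms, we obtain K\"ahler forms $\omega_\nu\to\omega$ with $[\omega_\nu]=\alpha_\nu$.

On disjoint balls around the fixed points, write $\omega_\nu-\omega=d\beta_\nu$ with $\beta_\nu\to0$.
Put $\omega'_\nu:=\omega_\nu-d(\chi\beta_\nu)$ for a fixed cutoff function $\chi$.
Then $\omega'_\nu=\omega$ near $\Fix(\phi)$, and $\omega'_\nu$ is isotopic to $\omega_\nu$ for large $\nu$ by Moser's theorem.

Since $\phi$ is Torelli, the forms $\phi^*\omega'_\nu-\omega'_\nu$ are exact.
They tend to zero and vanish on fixed balls around $\Fix(\phi)$.
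So they have primitives which tend to zero and vanish on fixed smaller balls.
Moser's argument now gives diffeomorphisms $f_\nu\to\id$, equal to the identity on these balls, such that $\phi\circ f_\nu$ preserves $\omega'_\nu$.

For large $\nu$, the map $\phi':=\phi\circ f_\nu$ has no new fixed points.
It inherits a grading from $\phi$ by continuity, and its graded germs at the fixed points are those of $\phi$.
\end{proof}

\section{Homological mirror symmetry}
\subsection{Graphs and bimodules}\label{quilt}
Let $\F:=\Fuk(X,\omega)$ be the Fukaya category over $\Lambda$, as in \cite{Sei3,SS}.
Its objects are {\it strictly unobstructed}: each graded Lagrangian brane $L$ comes with an almost complex structure $J_L$ admitting no non-constant sphere and no non-constant disc with boundary on $L$.
Perturbation data are required to equal $J_L$ along boundary components labelled by $L$.

In $X^-\times X=(X\times X,-\omega\oplus\omega)$ we consider two kinds of branes:
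\begin{itemize}
\item products $K\times L$ of objects of $\F$, with the structure $(-J_K)\oplus J_L$;
\item graphs $\Gamma_\phi$ of graded symplectomorphisms, with the structure $(-J)\oplus\phi_*J$, where $J$ admits no spheres.
\end{itemize}
They are strictly unobstructed too, since a holomorphic disc on $\Gamma_\phi$ doubles to a $J$-holomorphic sphere.
The same construction therefore makes them the objects of an $A_\infty$ category $\W$.
Indeed, no bubble can form at the boundary.
Interior sphere bubbles have codimension at least two for generic domain-dependent data, because $c_1=0$ \cite{HS}.

Write $\Delta:=\Gamma_{\id}$.
Unfolding strips into cylinders gives
\begin{equation}\label{graph}
HF^*(\phi)\simeq HF^*(\Gamma_\phi,\Delta),\qquad HF^*(\Gamma_\phi,\Gamma_\phi)\simeq H^*(X,\Lambda),
\end{equation}
see \cite[Section 3]{Sei2}.

We relate $\W$ to $\F$ by the quilted strips of Ma'u \cite{Mau}, as Ganatra does in the exact case \cite{Gan1}.
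Such a strip consists of two parallel strips mapping to $X$, joined along a seam.
The seam is labelled by objects of $\W$, the two outer boundaries by objects of $\F$, and all three lines carry marked points.
Folding along the seam gives a strip in $X^-\times X$.
We use perturbation data which are split near the outer boundaries, and which equal the prescribed almost complex structures along all three lines.

The widths of the strips are fixed.
So the only bubbles, besides those recorded by the marked points, are spheres and discs for the prescribed structures, and interior spheres.
They are excluded exactly as above.
The ends of one-dimensional moduli spaces thus come from the breaking of the strip and from collisions of marked points on one line, as in the exact case.
The counts define an $A_\infty$ functor $\M$ from $\W$ to $\F$-bimodules with
\[
\M(W)(K,L)=CF^*(K\times L,W).
\]
By the argument of \cite[Section 10]{Sei1}, it is independent of the auxiliary choices up to quasi-isomorphism.
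It has the following properties.
\begin{itemize}
\item[(M1)] On cohomology, morphisms of $\W$ act on $\M(W)(K,L)$ by composition in $\W$.
Indeed, a quilted strip with a single marked point, lying on the seam, folds to a triangle.
\item[(M2)] There is an isomorphism of bimodules over $H^*(\F)$
\[
H^*\M(K'\times L')(K,L)\simeq HF^*(K',K)\otimes HF^*(L,L'),
\]
taking the unit of $K'\times L'$ to $1\otimes1$.
This is the K\"unneth formula, seen by choosing split data.
\item[(M3)] $\M(\Gamma_\phi)$ is quasi-isomorphic to $(K,L)\mapsto CF^*(L,\phi K)$, the bimodule of the functor $\phi_*$.
Indeed, applying $\phi$ to the first strip and erasing an unmarked seam turns a quilted strip into an ordinary disc in $X$.
\item[(M4)] $\M$ intertwines the action of $\phi\times\phi$ on $\W$ with conjugation by $\phi_*$.
This follows by transporting all choices by $\phi$.
\end{itemize}

\subsection{Floer cohomology and Hochschild cohomology}
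We now resolve graphs by products of Lagrangians.
This method goes back to Abouzaid--Smith \cite{AS}.
The use of smoothness to obtain generation follows Ganatra \cite{Gan2} and Sanda \cite{San}.

\begin{thm}\label{HF-HH}
Suppose that $\F$ contains a non-zero smooth full subcategory $\A$ with finitely many objects.
Then the following hold.
\begin{enumerate}
\item $\A$ split-generates $\F$.
\item $HF^*(\phi)\simeq HH^*(\phi_*)$ for every graded symplectomorphism $\phi$.
\item If $\phi$ is Torelli, then $\phi_*$ acts trivially on $HH^*(\F)$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $\T$ be the split-closed derived category of $\W$, and $\P\subset\T$ the thick subcategory generated by the $K\times L$ with $K,L\in\A$.
Let $\M_\A$ be the functor $\M$ followed by restriction to $\A$-bimodules.

\smallskip
{\it Step 1.}
Let $P=K\times L$ with $K,L\in\A$.
By the Yoneda lemma, the unit in $H^0\M(P)(K,L)$ defines a morphism to $\M(P)$ from the bimodule represented by $(K,L)$.
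It is a quasi-isomorphism by (M2).
By (M1), for $W\in\W$ the composite
\[
\Hom^*(P,W)\to\Hom^*(\M_\A P,\M_\A W)\simeq H^*\M(W)(K,L)=\Hom^*(P,W)
\]
is the identity.
Passing to cones and summands, we obtain
\begin{equation}\label{ff}
\Hom^*(P,W)\simeq\Hom^*(\M_\A P,\M_\A W)\qquad(P\in\P,\ W\in\T).
\end{equation}
In particular $\M_\A$ identifies $\P$ with the category of perfect $\A$-bimodules.

\smallskip
{\it Step 2.}
We claim that $\Gamma_\phi\in\P$ whenever $\M_\A\Gamma_\phi\ne0$.
The bimodule $\M_\A\Gamma_\phi$ has finite-dimensional cohomology, so it is perfect because $\A^{\mathrm{op}}\otimes\A$ is smooth.
By Step 1 there is an exact triangle
\[
W'\to\Gamma_\phi\to C\to W'[1]
\]
with $0\ne W'\in\P$ and $\Hom^*(\P,C)=0$.

For a product $P$, composition followed by the trace $HF^4(P,P)\to\Lambda$ gives a map
\[
\Hom^*(W,P)\to\Hom^{4-*}(P,W)^\vee,
\]
natural in $W\in\T$.
By Poincar\'e duality it is bijective for $W\in\W$, hence for all $W\in\T$.
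Therefore $\Hom^*(C,\P)=0$, and $\Gamma_\phi\simeq W'\oplus C$.
But $\Hom^0(\Gamma_\phi,\Gamma_\phi)=\Lambda$ by (\ref{graph}), so $C=0$.

\smallskip
{\it Step 3.}
By (M3), $\M_\A\Delta$ is the diagonal bimodule of $\A$, which is non-zero.
So $\Delta\in\P$.
Applying $\M$, we see that the diagonal bimodule of $\F$ is split-generated by bimodules represented by pairs of objects of $\A$.
Tensor this with the Yoneda module of $E\in\F$.
It follows that $E$ is split-generated by objects $CF^*(K,E)\otimes L$ with $K,L\in\A$, which proves (1).

Now $\phi_*$ is an autoequivalence of $\per(\A)$, so its bimodule $\M_\A\Gamma_\phi$ is non-zero, and $\Gamma_\phi\in\P$.
By (\ref{graph}), (\ref{ff}) and (M3),
\[
HF^*(\phi)\simeq\Hom^*(\M_\A\Gamma_\phi,\M_\A\Delta)=HH^*(\phi_*).
\]
This proves (2).
For the identity map it gives $H^*(X,\Lambda)\simeq HH^*(\F)$.
This isomorphism is equivariant by (M4), whence (3).
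\end{proof}

The hypothesis is supplied by mirror symmetry.

\begin{thm}[Hacking--Keating \cite{HK}]\label{HK}
If $[\omega]$ is integral, the derived Fukaya category of $(X,\omega)$ over $\CC((q))$ is $A_\infty$-equivalent to the derived category of a projective K3 surface over $\CC((q))$.
\end{thm}

Suppose that $[\omega]$ is rational.
Rescale $\omega$ to be integral, take finitely many branes which split-generate the category in Theorem \ref{HK}, and extend scalars to $\Lambda$.
This gives a subcategory $\A$ as in Theorem \ref{HF-HH}, with
\begin{equation}\label{mirror}
\per_{\mathrm{dg}}(\A)\simeq\per_{\mathrm{dg}}(Y)
\end{equation}
for a projective K3 surface $Y$ over $\Lambda$.

\begin{cor}\label{entropy}
Suppose that the Fukaya category of $(X,\omega)$ is non-zero and smooth, for instance that $[\omega]$ is rational.
Then every symplectomorphism $\phi$ satisfies
\[
h_{\mathrm{Floer}}(\phi)=h_{HH^*}(\phi_*)\le h_{\mathrm{cat}}(\phi_*).
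\]
\end{cor}
\begin{proof}
A smooth proper category is split-generated by finitely many objects, so Theorem \ref{HF-HH} applies to all the $\phi^n$.
The inequality is \cite[Theorem 2.10]{KO}.
\end{proof}

\subsection{The Conley conjecture for the symplectic Torelli group}
We combine the results above, now for an arbitrary K\"ahler form.

\begin{prop}\label{four}
Let $\phi$ be a Torelli symplectomorphism of a symplectic K3 surface with finitely many fixed points.
Then there exist $d\in\ZZ$ and $x,y\in\Fix(\phi)$ with
\[
HF^{\loc}_{d+2}(\phi,x)\ne0\quad\text{and}\quad HF^{\loc}_{d-2}(\phi,y)\ne0.
\]
\end{prop}
\begin{proof}
By Lemma \ref{rational}, we may assume that $[\omega]$ is rational.
Let $\Phi$ be the autoequivalence of $\D^b(Y)$ corresponding to $\phi_*$ under (\ref{mirror}).
By Theorem \ref{HF-HH}, it acts trivially on $HH^*(Y)$, and $HF^*(\phi)\simeq HH^*(\Phi)$.

The surface $Y$ and the kernels of $\Phi^{\pm1}$ are defined over a finitely generated extension of $\QQ$, which embeds in $\CC$.
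Extension of the base field commutes with $\Ext$ groups.
So we obtain an autoequivalence $\Phi_\CC$ of a complex K3 surface $Y_\CC$, acting trivially on $HH^*(Y_\CC)$, with
\[
\dim_\CC HH^i(\Phi_\CC)=\dim_\Lambda HF^i(\phi).
\]

The $HH^*(Y_\CC)$-module $HH_*(Y_\CC)$ is generated by the line $HH_2(Y_\CC)$, so $\Phi_\CC$ acts on it by a scalar.
This action agrees with the one on $H^*(Y_\CC,\CC)$ by \cite[Theorem 1.2]{MS}.
The latter preserves the Mukai lattice, so the scalar is $\pm1$.
Hence $\Phi_\CC$ or $\Phi_\CC[1]$ belongs to $\Aut^0(\D^b(Y_\CC))$.

By Proposition \ref{lower}, the Floer homology of $\phi$ is non-zero in two degrees at distance four.
The claim follows from (L2).
\end{proof}

\begin{thm}\label{Conley}
Let $\phi$ be a Torelli symplectomorphism of a symplectic K3 surface.
If $\Fix(\phi)$ is finite, then $\phi$ has a periodic point of minimal period $p$ for every sufficiently large prime $p$.
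In any case, $\phi$ has infinitely many periodic points.
\end{thm}
\begin{proof}
Assume that $\Fix(\phi)$ is finite, and write $\hmu(x):=\hmu(\phi,x)$.
Every large prime $p$ has the following properties.
\begin{enumerate}
\item[(a)] For $x\in\Fix(\phi)$, no eigenvalue of $d\phi_x$ other than $1$ is a $p$-th root of unity.
\item[(b)] For $x,y\in\Fix(\phi)$, either $\hmu(x)=\hmu(y)$ or $p\,|\hmu(x)-\hmu(y)|>8$.
\item[(c)] Proposition \ref{SDM} holds with $k=p$ for every SDM of $\phi$.
\end{enumerate}
Suppose that $\Fix(\phi^p)=\Fix(\phi)$.
By Proposition \ref{four} for $\phi^p$ and (L1), there are $d\in\ZZ$ and $x,y\in\Fix(\phi)$ such that $HF^{\loc}_{d+2}(\phi^p,x)\ne0$ and
\[
d\le p\hmu(x)\le d+4,\qquad d-4\le p\hmu(y)\le d .
\]
By (b) we have $\hmu(x)=\hmu(y)$, and so $p\hmu(x)=d$.
Thus $x$ is an SDM of $\phi^p$.
By (a) and (L3), it is an SDM of $\phi$.

By (c), there is $y'\in\Fix(\phi^p)=\Fix(\phi)$ with
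\[
1\le p\,(\hmu(y')-\hmu(x))\le5,
\]
contradicting (b).
So $\phi^p$ has a fixed point which is not fixed by $\phi$, and its minimal period is $p$.
\end{proof}

\begin{cor}\label{unipotent}
Let $\phi$ be a symplectomorphism of a symplectic K3 surface with finitely many periodic points.
Then some power of $\phi$ acts on $H^2(X,\ZZ)$ by a unipotent isometry $u\ne\id$.
Moreover, $[\omega]^\perp\cap H^2(X,\ZZ)$ contains a non-zero isotropic vector.
\end{cor}
\begin{proof}
By Shub--Sullivan \cite{ShS}, a $C^1$ map of a closed manifold with finitely many periodic points has bounded Lefschetz numbers.
Here these are $2+\mathrm{tr}\bigl((\phi^*)^n|_{H^2}\bigr)$, so $\phi^*$ has spectral radius one.
By Kronecker's theorem some power $u$ of $\phi^*$ is unipotent, and $u\ne\id$ by Theorem \ref{Conley}.

Take $j$ maximal with $(u-1)^j\ne0$.
A non-zero vector in the image of $(u-1)^j$ is fixed by $u$ and orthogonal to all fixed vectors.
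It is therefore isotropic and orthogonal to $[\omega]$.
\end{proof}

\section{Outlook}
\subsection{Unipotent mapping classes}
Corollary \ref{unipotent} leaves one case open.

\begin{question}
Does some symplectic K3 surface admit a symplectomorphism with finitely many periodic points?
\end{question}

Our proof does not extend to this case, because Proposition \ref{lower} fails for unipotent autoequivalences.
Indeed, let $Y$ be an elliptic K3 surface with $24$ nodal fibers and a section disjoint from the zero section, and let $f$ be the translation by this section.
Then $f^*$ is unipotent on cohomology, and the fixed points of $f$ are the $24$ nodes.
They are transverse, since the Lefschetz number is $24$.
Hence $HH^*(f^*)$ is concentrated in degree $2$.

\subsection{Exponential growth}
By Corollary \ref{entropy}, the equality $h_{\mathrm{Floer}}=h_{\mathrm{cat}}$ for a rational K\"ahler class is now a question about the mirror surface alone.
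It would follow from an affirmative answer to the K3 case of \cite[Question 2.13]{KO}.

\begin{question}
Does $h_{HH^*}(\Phi)=h_{\mathrm{cat}}(\Phi)$ hold for every autoequivalence $\Phi$ of the derived category of a projective K3 surface?
\end{question}

If it does, then for rational $[\omega]$ every symplectomorphism of positive categorical entropy with non-degenerate iterates has exponentially many periodic points along a sequence of periods.

\end{document}
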